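\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb Z[i]}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sad}{sad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}

\title{The Limiting Pattern of the Rotor-Router Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{\large Introduction}

In rotor-router aggregation, $n$ particles are released one after another from the origin of $\Z^2$. Every site carries a rotor, initially pointing east. A particle arriving at an empty site stays there. A particle arriving at an occupied site leaves in the direction of the rotor, and the rotor then makes a quarter turn counterclockwise. Propp proposed this rule as a deterministic counterpart of internal DLA (\cite{LBG}, 1992), and Levine (\cite{Levine}, 2004) began its analysis.

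Simulations show two striking things. The first is that the occupied set $A_n$ is very round. Levine and Peres (\cite{LP09}, 2009; \cite{LP17}, 2017) proved that it differs from the disc of radius $r=\sqrt{n/\pi}$ only in an annulus of width $O(\log r)$. The second is the intricate picture that appears when each site is colored by the final direction of its rotor. The most conspicuous features of this picture have been observed to line up on a square lattice after the change of variable $z\mapsto 1/z^2$ (see \cite{Thesis,Propp}). Friedrich and Levine (\cite{FL}, 2013), who computed it for $n=10^{10}$, remarked that the patterns were poorly understood even heuristically. Dandekar and Dhar (\cite{DD}, 2014) described the patterns in a variant of the model, and Bou-Rabee and Peres (\cite{BP}, 2026) proved a shape theorem for a single walker among random rotors. We know of no published limit theorem for the picture in $A_n$.

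This paper proves one. Identify $\Z^2$ with the Gaussian integers $\G$, and let $R_n(z)\in\{1,i,-1,-i\}$ be the final direction of the rotor at $z$. Put
\begin{equation}\label{PM}
P_n(z)=\frac{n}{2\pi z}+\frac{z-1}{2},\qquad M(w)=\frac12-\frac1{2w^2},
\end{equation}
so that $P_n'(z)=M(z/r)$. We show that there is a single measurable function $\Phi$, independent of $n$ and periodic in both of its complex variables, such that near a typical site $z$ the picture is
\[
R_n(z+x)=\Phi\bigl(M(z/r),\;P_n(z)+M(z/r)\,x\bigr),\qquad x\in\G,
\]
in the sense of local convergence (Theorem~\ref{main}). In particular, for every $\epsilon>0$ a fixed step function of $M(z/r)$ and $P_n(z)$ predicts all but $\epsilon n$ of the final rotors, for all large $n$. Every finite pattern of rotors has a limiting local density, and at the point $z=rw$ this density is a doubly periodic function of $1/w^2$.

Levine \cite{Levine} found that in one dimension the model can generate a Sturmian word, that is, a coding of an irrational rotation of the circle. Our result says that the two-dimensional picture is locally a coding of a $\Z^2$-action by rotations of the torus $\C/\G$, with $M(z/r)$ as its slope and $P_n(z)$ as its intercept. Sturmian words are governed by the continued fraction of their slope, and our proof runs through the complex continued fraction of $M(z/r)$. For the abelian sandpile, weak convergence of the picture is due to Pegden and Smart (\cite{PS13}, 2013), and its periodic patterns were explained in \cite{LPS,PS20}. Those arguments rest on a scaling limit that solves a partial differential equation, and they are not used here.

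The paper is organized as follows.

In section 1, we encode a rotor configuration by a pair of functions with discrete increments that satisfy the Cauchy--Riemann equations up to an error of exactly $\pm\frac12$ on each edge. The encoding is a form of the correspondence between spanning trees and orientations modulo cycle and cut reversal \cite{Gioan,Bernardi}, whose connection with planar rotor-routing is due to Baker and Wang \cite{BW}.

In section 2, we define a Legendre transform of such pairs, and prove that it preserves the error $\pm\frac12$ while sending the slope $M$ to $1/M$. The idea of selecting a critical value by minimax comes from the theory of generating functions \cite{Viterbo}.

In section 3, we iterate the transform along the continued fraction of $M$. For almost every $M$ this produces pairs that can be modified in prescribed ways on arbitrarily large scales.

In section 4, we use these pairs to prove that a stationary rotor state is determined by its slope and intercept.

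In section 5, we show that local limits of the aggregate are stationary rotor states, identify their intercepts, and deduce the main theorem.

In section 6, we list some questions that remain open.

\section{\large Preliminaries}

Vertices are the points of $\G$, and faces are identified with their centers in $\G+\frac{1+i}2$. An oriented edge $e$ is identified with its midpoint, together with its direction $\eta_e\in\{1,i,-1,-i\}$. Its left and right faces are $e\pm i\eta_e/2$. A {\it $*$-path} is a lattice path in which diagonal steps are also allowed.

A {\it flow} is an antisymmetric function on oriented edges. Its divergence at a vertex is its sum over the outgoing edges, and its curl at a face is its counterclockwise sum around the face. For functions $\beta$ on vertices and $\alpha$ on faces, put
\[
d\beta(e)=\beta(e+\tfrac{\eta_e}2)-\beta(e-\tfrac{\eta_e}2),\qquad
d^*\alpha(e)=\alpha(e+\tfrac{i\eta_e}2)-\alpha(e-\tfrac{i\eta_e}2).
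\]
The curl-free flows are those of the form $d\beta$, and the divergence-free flows are those of the form $d^*\alpha$. For $P:\C\to\C$ write $[P](e)=\Re(\eta_eP(e))$. If $Q$ is a quadratic polynomial, then
\[
[Q']=d\Re Q=d^*\Im Q .
\]
For $c\in\G$ let $Q_c(z)=\frac c2z^2+\frac{1+i}{2}(\Re c)z$. The flow $[Q_c']$ is integer-valued.

An {\it orientation} is a flow $\omega$ with values $\pm\frac12$. We regard each edge as directed so that $\omega=+\frac12$. A {\it directed cut} is a finite set of vertices whose boundary edges are all directed inward or all directed outward.

\subsection{\normalsize Rotors and orientations}

Let $R:\G\to\{1,i,-1,-i\}$ be a rotor configuration. The {\it last exit} from $x$ is the edge leaving $x$ in the direction $-iR(x)$. Let $\rho(x)$ be the face on its left, and let
\[
t(y)=\#\{x:\rho(x)=y\}.
\]
Thus $t(y)$ counts the last exits that run counterclockwise around the face $y$. We call $R$ {\it acyclic} if the last exits form no directed cycle, including cycles of length two.

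Let $u(x)$ be the number of exits from $x$ during the aggregation, so that $R_n=i^u$, and let $F(e)$ be the net number of particles that cross $e$.

\begin{lemma}\label{curlF}
For the configuration $R_n$ we have $\curl F=t-1$, and the last exits from the sites with $u>0$ form no cycle.
\end{lemma}

\begin{proof}
For $0\le k\le3$, the number of exits from $x$ in the direction $i^k$ is $N_k(x)=\lceil (u(x)-k)/4\rceil$. Let $x_0,\dots,x_3$ be the corners of a face, counterclockwise from the southwest. With indices mod $4$, the curl of $F$ there is $\sum_k(N_k-N_{k+1})(x_k)$. The $k$-th term is the indicator that $u(x_k)\equiv k+1$ (mod $4$), minus $1$ if $k=3$. This gives the first claim. If there were a cycle, the latest of its last exits would send a particle to an occupied site of the cycle, from which it would have to exit still later.
\end{proof}

\begin{lemma}\label{orient}
If $R$ is acyclic, there is an orientation $\omega$ with $\curl\omega=t-1$. Every such $\omega$ has the following properties.

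(i) Every simple directed cycle runs counterclockwise.

(ii) Let $Y$ be a finite $*$-connected set of faces whose boundary edges are all directed with $Y$ on their left. Then $\rho(x)\notin Y$ for at most one corner $x$ of a face of $Y$.
\end{lemma}

\begin{proof}
The last exits from the vertices of a box form a spanning tree of the box with wired boundary. The remaining edges are dual to a spanning tree of the faces, which we root at a face on the rim. Direct the last exits away from their sources. Direct each remaining edge so that, of the two faces it separates, the one farther from the root lies on its left. An interior face $y$ then has $t(y)+1$ counterclockwise edges, so its curl is $t(y)-1$. Compactness gives $\omega$ on the whole plane.

If a simple clockwise cycle enclosed the set of faces $Y$, then $\sum_Yt=|Y|-\frac12|\partial Y|$. But by Euler's formula there are $|Y|-\frac12|\partial Y|+1$ vertices strictly inside the cycle, and each has $\rho(x)\in Y$. This proves (i). In (ii) we have $\sum_Yt=|Y|+\frac12|\partial Y|$, and by Euler's formula the faces of $Y$ have at most $|Y|+\frac12|\partial Y|+1$ corners.
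\end{proof}

\subsection{\normalsize Conjugate pairs}

A {\it pair} consists of functions $\beta$ on vertices and $\alpha$ on faces such that $d\beta$ is integer-valued and
\[
\omega=d^*\alpha-d\beta
\]
is an orientation. For example, $(\Re \ell z,\Im mz)$ is a pair whenever $\ell$ is a corner of the face $m$. Adding $(\Re Q,\Im Q)$ to a pair gives a pair with the same orientation, if $Q=Q_c$ or $Q(z)=cz$ with $c\in\G$.

Suppose that $(\beta,\alpha)$ and $(\beta',\alpha')$ are pairs. On each edge, $d(\beta-\beta')$ and $d^*(\alpha-\alpha')$ are integers that differ by at most one. Hence
\begin{equation}\label{sign}
d(\beta-\beta')\cdot d^*(\alpha-\alpha')\ge0 .
\end{equation}
If equality holds in (\ref{sign}) on an edge where $d^*(\alpha-\alpha')>0$, then
\begin{equation}\label{reversal}
d^*(\alpha-\alpha')=1,\qquad \omega=\tfrac12,\qquad \omega'=-\tfrac12
\end{equation}
on that edge.

Let $P$ be an affine function on $\C$. A function $H$ on a translate of $\G$ has {\it gradient $P$ with error $\kappa$} if $|dH-[P]|\le\kappa$. A pair has gradient $P$ with error $\kappa$ if $\beta$ does. In that case $\alpha$, as a function on the lattice of faces, has gradient $-iP$ with error $\kappa+\frac12$. We call $P'$ the {\it slope} of the pair.

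\section{\large A discrete Legendre transform}

\subsection{\normalsize Saddle values}

Let $H$ have gradient $A(z-z_0)$ with finite error, where $A\neq0$. Then $H=\frac12\Re A(z-z_0)^2+O(1+|z|)$. The four rays on which the quadratic term vanishes bound two positive and two negative sectors. Near each ray and far from $z_0$, the function $H$ is strictly monotone in a lattice direction. So outside a large box each of the sets $\{H>\theta\}$ and $\{H\ge\theta\}$ consists of two pieces, the {\it positive ends}, and its complement consists of two {\it negative ends}.

We draw the boundary of such a set on the dual lattice. At a face with exactly two corners in the set, diagonally opposite, the boundary turns so as to separate those corners. The resulting {\it level lines} are finitely many loops and two doubly infinite lines. If the positive ends are joined by a lattice path within the set, each infinite line connects the two rays that bound a negative sector. Otherwise each connects the two rays that bound a positive sector.

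The {\it saddle value} $\sad H$ is the largest $\theta$ for which a lattice path in $\{H\ge\theta\}$ joins the positive ends. Such a path meets every $*$-path that joins the negative ends. Its excursions outside a large box can be replaced by arcs of the boundary of the box, so $\sad H$ is the maximum, over finitely many finite paths, of the minimum of $H$ along the path. If $H$ and $H'$ have the same gradient, one box serves for all the functions $(1-s)H+sH'$ with $0\le s\le1$. Their saddle value is therefore continuous and piecewise linear in $s$.

\begin{lemma}\label{local}
Suppose that $H$ and $H'$ both have gradient $A(z-z_0)$ with error $\kappa$. Let $B$ be the closed disc of radius $\sqrt2\,\kappa/|A|+2$ about $z_0$. Then
\[
\min_B(H'-H)\le\sad H'-\sad H\le\max_B(H'-H).
\]
\end{lemma}

\begin{proof}
Let $H_s=(1-s)H+sH'$. After adding the same arbitrarily small function to $H$ and $H'$, we may assume that $H_s$ is injective on a large box for all but finitely many $s$. For such $s$, an optimal path has a unique lowest vertex $\ell$, and the derivative of $\sad H_s$ is $(H'-H)(\ell)$. It suffices to show that $\ell\in B$.

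If not, the real or the imaginary part of $A(\ell-z_0)$ exceeds $\kappa+\sqrt2|A|$ in absolute value. The edges of the $3\times3$ block around $\ell$ have their midpoints within $\sqrt5/2<\sqrt2$ of $\ell$. So $H_s$ is strictly increasing in one lattice direction throughout the block, say eastward. Then the west neighbor of $\ell$ is lower than $\ell$, and the east neighbor is higher. If the north neighbor is higher, so is the northeast corner, and likewise in the south. Thus the two neighbors of $\ell$ on the path can be joined through vertices higher than $\ell$, contradicting optimality.
\end{proof}

The real and imaginary parts of a holomorphic function have the same critical points. The next lemma is a discrete form of this fact.

\begin{lemma}\label{coincide}
Let $H$ be a function on vertices and $K$ a function on faces. Suppose that $dH$ and $d^*K$ both differ by a bounded amount from $[P]$, for a nonconstant affine $P$, and that $dH\cdot d^*K\ge0$ on every edge. Then there are a face $m$ and a corner $\ell$ of $m$ with $H(\ell)=\sad H$ and $K(m)=\sad K$.
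\end{lemma}

\begin{proof}
Write $h=\sad H$ and $k=\sad K$, and suppose that no face with $K=k$ has a corner with $H=h$. We will find a $*$-path in $\{H<h\}$ joining the negative ends of $H$, which is impossible.

Orient the level lines of $K$ with the higher values on their left. Then $H$ is nondecreasing along them. The four rays of $K$ bisect the four sectors of $H$, so each infinite level line of $K$ runs from a negative sector of $H$ to a positive one. Fix a positive sector, and let $\lambda$ and $\lambda'$ be the level lines of $\{K>k\}$ and $\{K\ge k\}$ that end in it. By the definition of $k$, these two sets pair the rays differently. Hence $\lambda$ and $\lambda'$ start in different negative sectors.

Let $\Gamma$ be the infinite level line of $\{H>h\}$ that cuts off the chosen sector. The sign condition shows that $K$ is monotone along $\Gamma$. So $\lambda$ crosses $\Gamma$ at the unique edge $e$ where $K$ passes between values $\le k$ and values $>k$. Likewise $\lambda'$ crosses $\Gamma$ at the unique edge $e'$ where $K$ passes between values $<k$ and values $\ge k$.

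Suppose that $e\ne e'$. The faces of $\Gamma$ between these two edges have $K=k$, so their corners have $H\neq h$. The lower endpoints of the edges crossed by $\Gamma$ from $e$ to $e'$ therefore form a $*$-path in $\{H<h\}$. The initial parts of $\lambda$ and $\lambda'$ extend it to the two negative ends.

Suppose that $e=e'$, and follow $\lambda$ and $\lambda'$ backward from this edge. At a vertex with $H=h$, the sets $\{K>k\}$ and $\{K\ge k\}$ contain the same adjacent faces, so the two lines take the same turn. They therefore stay together until they reach a vertex with $H<h$. From there they lead to the two negative ends within $\{H<h\}$.
\end{proof}

\subsection{\normalsize The transform}

Let $(\beta,\alpha)$ be a pair with gradient $P$, finite error, and nonzero slope $A$. For a vertex $x$ and a face $y$, define functions of a vertex $\ell$ and of a face $m$ by
\[
H_x(\ell)=\Re(x\ell)-\beta(\ell),\qquad K_y(m)=\Im(ym)-\alpha(m).
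\]
The {\it Legendre transform} of the pair is
\[
\hat\beta(x)=\sad H_x,\qquad \hat\alpha(y)=\sad K_y .
\]
Note that $\hat\beta$ depends only on $\beta$, and $\hat\alpha$ only on $\alpha$.

\begin{theorem}\label{legendre}
The Legendre transform is a pair. If $(\beta,\alpha)$ has gradient $P$ with error $\kappa$, then $(\hat\beta,\hat\alpha)$ has as its gradient the inverse function $P^{-1}$, of slope $1/A$, with error $\sqrt2(\kappa+\frac12)/|A|+2$.
\end{theorem}

\begin{proof}
If $x$ is a corner of $y$, then $dH_x$ and $d^*K_y$ are integer-valued, and their difference on an edge of direction $\eta$ is $\Re\eta(x-y)+\omega\in\{0,\pm1\}$. Thus $dH_x\cdot d^*K_y\ge0$.

Fix an edge $e$ of direction $\eta$, with initial vertex $x$ and right face $y$. For $s,s'\in[0,1]$ put
\[
H^s(\ell)=H_x(\ell)+s\Re(\eta\ell),\qquad K^{s'}(m)=K_y(m)+s'\Re(\eta m).
\]
These interpolate between the functions belonging to the two endpoints of $e$, and between those belonging to its two faces. Each endpoint is a corner of each face, so $dH^s\cdot d^*K^{s'}\ge0$ by bilinearity. Let $h(s)=\sad H^s$ and $k(s')=\sad K^{s'}$.

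Take $s$ and $s'$ to be irrational points of differentiability. Near $s$ we have $h(s)=H^s(\ell_1)$ for a fixed vertex $\ell_1$. The values of $H_x$ differ by integers, so every vertex $\ell$ with $H^s(\ell)=h(s)$ satisfies $\Re(\eta\ell)=\Re(\eta\ell_1)=h'(s)$. In the same way, every face $m$ with $K^{s'}(m)=k(s')$ satisfies $\Re(\eta m)=k'(s')$. By Lemma~\ref{coincide} we can take $\ell$ to be a corner of $m$, and so $|h'(s)-k'(s')|=\frac12$. Integrating over $s$ and $s'$ gives
\[
|d\hat\beta(e)-d^*\hat\alpha(e)|\le\tfrac12 .
\]
Every value of $H^1$ differs from every value of $H^0$ by an integer, and every value of $K^1$ differs from every value of $K^0$ by an element of $\Z+\frac12$. So $d\hat\beta(e)\in\Z$ and $d^*\hat\alpha(e)\in\Z+\frac12$, and the transform is a pair.

Finally, $H^0$ and $H^1$ both have gradient $e-P$ with error $\kappa+\frac12$, and this gradient vanishes at $P^{-1}(e)$. Since $H^1-H^0=\Re(\eta\ell)$, the error bound follows from Lemma~\ref{local}.
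\end{proof}

\section{\large Continued fractions}

\subsection{\normalsize Iterating the transform}

Let $M=M_0$ lie in the square $|\Re M|,|\Im M|\le\frac12$. Its {\it Hurwitz continued fraction} is defined by
\[
1/M_{j-1}=c_j+M_j,
\]
where $c_j$ is a Gaussian integer nearest to $1/M_{j-1}$. The expansion terminates with some $M_j=0$ exactly when $M\in\Q(i)$. Call $M$ {\it generic} if the sequence $(M_j)$ is dense in the square, and call any complex number generic if it is congruent to such an $M$ modulo $\G$. The map $M_0\mapsto M_1$ has an ergodic invariant probability measure equivalent to Lebesgue measure (Nakada \cite{Nakada}; see also \cite{Hensley}). Hence almost every $M$ is generic.

Given a pair of slope $M_j$, add $(\Re Q_{c_j},\Im Q_{c_j})$ and take the Legendre transform. The result is a pair of slope $M_{j-1}$. Doing this for $j=J,\dots,1$ defines a map $T_J$ from pairs of slope $M_J$ to pairs of slope $M$, which acts on $\beta$ and $\alpha$ separately. Let
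\[
L_J=|M_0\cdots M_{J-1}|^{-1}\ge2^{J/2}.
\]
The point of the next proposition is that its constants do not depend on $J$.

\begin{prop}\label{iterate}
If a pair of slope $M_J$ has error $\kappa$, then its image under $T_J$ has error at most $\kappa+63$. Moreover, for each affine $P$ of slope $M_J$ there is a complex affine map $Z$, with $|Z'|=1/L_J$, that has the following property. If $(\beta,\alpha)$ and $(\beta',\alpha')$ both have gradient $P$ with error $\kappa$, then
\[
(-1)^J(T_J\beta'-T_J\beta)(z)
\]
lies between the minimum and the maximum of $\beta'-\beta$ on the disc of radius $4(\kappa+66)$ about $Z(z)$. The same holds for $\alpha$ and $\alpha'$.
\end{prop}

\begin{proof}
Put $\tau_j=\sqrt2|M_j|\le1$. By Theorem~\ref{legendre}, the successive errors satisfy $\kappa_{j-1}\le\tau_{j-1}\kappa_j+\frac52$. If $|M_j|>0.65$, then $M_j$ is within $0.12$ of a corner of the square. The reciprocal of a corner is a Gaussian integer, so $|M_{j+1}|<0.27$. Therefore $\tau_j\tau_{j+1}\le0.92$ for every $j$, and all the errors are at most $\kappa+\frac52\cdot\frac{2}{0.08}<\kappa+63$.

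Let $P_j$ be the gradient at the stage with slope $M_j$. By Lemma~\ref{local}, the difference of the two functions at a point $z$ of stage $j-1$ lies in the range of minus their difference at stage $j$, taken over the disc of radius $\kappa+66$ about $P_{j-1}(z)$. Each $P_j$ contracts distances by a factor of at least $\sqrt2$. So we may take $Z=P_{J-1}\circ\dots\circ P_0$.
\end{proof}

\begin{cor}\label{exist}
For every $M\in\C$ there is a pair of slope $M$ with error at most $63$.
\end{cor}

\begin{proof}
By adding some $Q_c$ we may assume that $M$ is in the square. If $M_J=0$, apply $T_J$ to the pair $(0,\Im\frac{1+i}2z)$. For general $M$, approximate by elements of $\Q(i)$, add linear pairs to keep the constant terms of the gradients bounded, and pass to a pointwise limit.
\end{proof}

\subsection{\normalsize Cuts and windows}

From now on, $C$ and the constants implied by $O(1)$ are absolute. In particular they do not depend on the large integer $N$ below.

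A {\it window} of scale $L$ and size $N$ for a pair $(\beta,\alpha)$ consists of a coordinate $\zeta=(z-z_0)/q$ with $|q|=L$, the disc $W=\{|\zeta|\le N\}$, and functions $\alpha_k$ and $\beta_k$, for $k\in\Z/4\Z$, such that:
\begin{enumerate}
\item[(W1)] $(\beta,\alpha_k)$ is a pair, and $\alpha_k-\alpha$ has finite support;
\item[(W2)] $(\beta_k,\alpha_k)$ and $(\beta_k,\alpha_{k-1})$ satisfy the definition of a pair on the edges in $W$;
\item[(W3)] on $W$ we have
\[
\beta_k-\beta=\Re(i^k\zeta)+O(1),\qquad \alpha_k-\alpha_{k-1}=\Re(i^k\zeta)+\mathrm{const}+O(1).
\]
\end{enumerate}
A disc {\it contains} the window if it contains $W$ and the supports in (W1).

\begin{prop}\label{windows}
For every sufficiently large $N$ there is a constant $D$ such that, for every generic $M$, each of the following holds for an unbounded set of scales $L$.

(i) There is a pair of slope $M$ with finite error such that every disc of radius $DL$ contains a directed cut, which in turn contains all the vertices of some disc of radius $L$.

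(ii) There is a pair of slope $M$ with finite error such that every disc of radius $DL$ contains a window of scale $L$ and size $N$.
\end{prop}

\begin{proof}
We may assume that $M$ is in the square. We begin with (ii). Choose $A_0$ much larger than $N$. For infinitely many $J$, the number $A=1/M_J$ satisfies
\[
A_0<|A|<2A_0,\qquad |\arg A|<1/100 .
\]
Take a pair of slope $A$ with gradient $P$ and error $63$, and let $(b,a)$ be its Legendre transform. This has slope $M_J$ and error at most $66$.

Fix a vertex $\ell_0$, let $m_k=\ell_0+i^k\frac{1+i}2$ be the faces around it, and write $w=z-P(\ell_0)$. Consider vertices $x$ and faces $y$ in the disc $|w|\le20N$. The functions $H_x$ and $K_y$ have gradients $-A(z-\ell_0)$ and $iA(z-\ell_0)$, with errors of order $N$, which is small compared with $|A|$. On the horizontal line through $\ell_0$, the function $H_x$ is therefore largest at $\ell_0$, and on the vertical line it is smallest at $\ell_0$. The function $K_y$ is larger at $m_1,m_3$ than at $m_0,m_2$. It increases along the diagonal staircases leading outward from $m_1$ and $m_3$, and decreases along those leading outward from $m_0$ and $m_2$. Hence
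\[
b(x)=H_x(\ell_0)=\Re(\ell_0x)+\mathrm{const},\qquad a(y)=\max\bigl(K_y(m_0),K_y(m_2)\bigr).
\]

Thus $a=\max(\lambda_0,\lambda_2)$ on the disc, where $\lambda_k(y)=\Im(m_ky)+\mathrm{const}$. We can choose the four constants so that each $\lambda_k-a$ is integer-valued and, after subtracting the same function $\Im(\ell_0y)+\mathrm{const}$ from all four, we have up to errors $O(1)$
\[
\lambda_0=-\lambda_2=\tfrac12(\Re w+\Im w),\qquad \lambda_1=-\lambda_3=\tfrac12(\Re w-\Im w).
\]
For $\lambda_0$ and $\lambda_2$ this uses $K_y(m_0)-K_y(m_2)=\Im((1+i)w)+O(1)$. Define
\begin{equation}\label{dome}
a_k=\max\bigl(a,\ \min(\lambda_k+4N,\ \lambda_1+8N,\ \lambda_3+8N)\bigr)
\end{equation}
on the disc, and $a_k=a$ outside it. Then $a_k=a$ for $|w|\ge12N$, and $a_k=\lambda_k+4N$ for $|w|\le2N$. Each $(b,\lambda_k)$ satisfies the definition of a pair on the disc, and this property is preserved by maxima and minima of functions that differ by integers. So $(b,a_k)$ is a pair.

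Put $b_k=b+\Re(i^kz)$. Then
\[
\bigl(b_k,\ a_{k+1}+\Im(i^kz)\bigr)\quad\text{and}\quad\bigl(b_k,\ a_{k+2}+\Im(i^kz)\bigr)
\]
are pairs. Since $m_{k+1}+i^k=m_k$ and $m_{k+2}+i^k=m_{k-1}$, their second members agree on $|w|\le2N$ with $a_k$ and $a_{k-1}$, up to constants. On the same disc, $a_k-a_{k-1}=\Re(i^kw)+\mathrm{const}$.

All these pairs have the same gradient, with error at most $68$. Apply $T_J$ to them, and set
\[
\beta=T_Jb,\quad \alpha=T_Ja,\quad \alpha_k=T_Ja_k,\quad \beta_k=T_Jb_k+\mathrm{const},
\]
and $\zeta=(-1)^J(Z-P(\ell_0))$. The radius in Proposition~\ref{iterate} is an absolute constant, which we may assume to be less than $N$. That proposition gives (W1), (W2) and (W3), with $L=L_J$. The window lies in $|\zeta|\le13N$. The points $P(\ell_0)$ form a square lattice of spacing $|A|$, so (ii) holds with $D=2A_0+20N$.

For (i), take instead $|\arg A-\frac\pi2|<1/100$, and center the construction at $P(m)$ for a face $m$. Vertices and faces now exchange roles. On the disc $|w|\le 20N$, the function $a$ is affine, and $b$ is the maximum of the two affine functions belonging to opposite corners of $m$. Formula (\ref{dome}) gives a pair $(b',a)$ such that $b'-b$ is nonnegative, is at least $1$ for $|w|\le2N$, and vanishes for $|w|\ge12N$. By Proposition~\ref{iterate}, the function $(-1)^J(T_Jb'-T_Jb)$ is nonnegative, and its support $S$ contains the vertices in $|\zeta|\le N$ and lies in $|\zeta|\le13N$. On the edges leaving $S$, the flow $d(T_Jb'-T_Jb)$ is nonzero with a constant sign. It is also the difference of two orientations. So $S$ is a directed cut for $(T_Jb,T_Ja)$.
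\end{proof}

\section{\large Stationary rotor states}

Fix a generic $M$. A {\it stationary flow} of slope $M$ consists of a random {\it intercept} $p\in\C/\G$ and a random divergence-free flow $\xi$, with the following properties.
\begin{itemize}
\item The flow $j=[Mz+p]+\xi$ takes its values in $\Z+\frac12$.
\item The joint law is invariant under $(p,\xi)\mapsto(p+Mx,\xi(x+\cdot))$, for $x\in\G$.
\item $\E\,\xi(e)^2<\infty$, and the averages of $\xi$ over large boxes tend to zero, for each edge direction.
\end{itemize}
We write $j=d^*\alpha$. The choice of a representative for $p$ changes $j$ by a constant integer flow and will not matter.

A {\it stationary pair} is a stationary flow together with a jointly stationary orientation $\omega$ such that $\curl\omega=\curl j$. Then $j-\omega=d\beta$, and $(\beta,\alpha)$ is a pair. A {\it stationary rotor state} is a stationary flow together with a jointly stationary acyclic rotor configuration $R$ such that $\curl j=t-1$.

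Every stationary rotor state can be equipped with an $\omega$ that makes it a stationary pair. To see this, choose $\omega$ measurably by Lemma~\ref{orient}, average over translations, and take a weak limit.

The pairs of Proposition~\ref{windows} also have stationary versions. If $P$ is the gradient, take a weak limit of averages of translates of $(P(0)\bmod\G,\ d^*\alpha-[P],\ \omega)$. The spatial average of the second component is a constant flow $[c]$. Subtract it, and add $c$ to the intercept. Whether a disc contains a cut or a window depends only on the values of $\omega$ near that disc, so the conclusions of Proposition~\ref{windows} persist.

Since $M\notin\Q(i)$, the rotations $p\mapsto p+Mx$ are uniquely ergodic, and $p$ is uniformly distributed. Stationary objects of slope $M$ can therefore be coupled so that they have the same intercept and are conditionally independent given it. Such a coupling is stationary. All the couplings below are stationary and have a common intercept.

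\subsection{\normalsize The flow is determined}

\begin{lemma}\label{zero}
For two coupled stationary pairs, equality holds in (\ref{sign}) on every edge, almost surely.
\end{lemma}

\begin{proof}
The flows $d^*(\alpha-\alpha')=\xi-\xi'$ and $d(\beta-\beta')=\xi-\xi'-\omega+\omega'$ are stationary and square integrable. The first is divergence-free and the second is curl-free, so their spectral components are orthogonal at every nonzero frequency. The first has no component at frequency zero. Hence the left side of (\ref{sign}), summed over one horizontal and one vertical edge, has expectation zero. It is nonnegative, so it vanishes.
\end{proof}

\begin{lemma}\label{gaps}
Let $X\subset\G$ be a stationary random set, and let $D$ be a constant. Suppose that for an unbounded set of scales $L$, almost surely $X$ misses some disc of radius $L$ that lies within distance $DL$ of the origin. Then $X$ is almost surely empty.
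\end{lemma}

\begin{proof}
The disc contains one of a bounded number of squares in a grid of mesh $L/2$. By the mean ergodic theorem, the proportion of $X$ in each of these squares tends in probability to the density of $X$. So the density is zero, and its expectation is the probability that $0\in X$.
\end{proof}

\begin{prop}\label{finite}
For two coupled stationary pairs, the graph formed by the edges with $d^*(\alpha-\alpha')\ne0$ has only finite components, almost surely.
\end{prop}

\begin{proof}
Couple the two pairs with a stationary pair $(\beta'',\alpha'')$ given by Proposition~\ref{windows}(i), and let $S$ be one of its directed cuts. By Lemma~\ref{zero} and (\ref{reversal}), the flow $d^*(\alpha''-\alpha)$ runs in the direction of $\omega''$ wherever it is nonzero. It is divergence-free, so its net flux out of $S$ is zero. Hence it vanishes on every boundary edge of $S$. The same is true of $d^*(\alpha''-\alpha')$, and therefore of $d^*(\alpha-\alpha')$. So no vertex of $S$ lies in an infinite component. Apply Lemma~\ref{gaps} to the set of vertices that do.
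\end{proof}

\begin{cor}\label{sameflow}
Two coupled stationary rotor states have the same flow $j$, and hence the same function $t$.
\end{cor}

\begin{proof}
Equip both states with orientations. If $d^*(\alpha-\alpha')\ne0$, then by Proposition~\ref{finite} this flow is positive along some simple cycle. By (\ref{reversal}), the cycle is directed for $\omega$ and its reverse is directed for $\omega'$. One of the two runs clockwise, contradicting Lemma~\ref{orient}(i).
\end{proof}

\subsection{\normalsize The rotors are determined}

The function $t$ does not by itself determine the rotors: for example, $t\equiv1$ for each of the four constant configurations. The windows are needed to exclude this kind of ambiguity.

\begin{theorem}\label{unique}
If $M$ is generic, then any two coupled stationary rotor states of slope $M$ satisfy $R=R'$ almost surely. Consequently the rotors of a stationary rotor state are a function of its intercept, and this function depends only on $M$.
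\end{theorem}

\begin{proof}
The second statement follows from the first by taking the conditionally independent coupling. To prove the first, let $(\bar\beta,\bar\alpha)$ be a stationary pair for the first state, with orientation $\bar\omega$. By Corollary~\ref{sameflow}, Lemma~\ref{orient} applies to $\bar\omega$ with either $R$ or $R'$.

\medskip\noindent{\it Step 1: arrows.}
At each vertex $x$ with $R(x)\neq R'(x)$, draw an {\it arrow} from the center of the face $\rho'(x)$ through $x$ to the center of the face $\rho(x)$. Since $t=t'$, every face has as many incoming arrows as outgoing ones. At $x$, the last exit of $R$ points to the right side of the arrow and the last exit of $R'$ points to its left side. If the arrows formed a simple closed curve, the last exits of one of the two configurations would therefore be trapped inside it, contradicting acyclicity. So every arrow begins an infinite path of arrows through distinct faces.

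Couple the two states with a stationary pair $(\beta,\alpha)$ given by Proposition~\ref{windows}(ii). We will show that if $N$ is a large enough absolute constant, then every window contains a disc of radius $L$ with no arrows. Lemma~\ref{gaps} will then finish the proof. Fix a window, and let $\omega_j$ be the orientation of $(\beta,\alpha_j)$. We measure all distances in the coordinate $\zeta$.

\medskip\noindent{\it Step 2: directed paths in the window.}
By (W2), the functions $\beta_j-\beta$ and $\beta_{j+1}-\beta$ are nondecreasing along every edge of $W$ directed by $\omega_j$. They are thus constant on any closed directed path in $W$. By (W3), such a path has diameter at most $C$.

Let
\[
S=\{x\in W:\beta_k(x)-\beta(x)\le N/2\ \text{ for all }k\}.
\]
Up to an error $O(1)$, this is the square $|\Re\zeta|,|\Im\zeta|\le N/2$. We claim that for each $j$, at most $CN$ edges are directed into $S$ by $\omega_j$.

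On an edge leaving $S$, one of the functions $\psi=\beta_k-\beta$ passes from a value $\le N/2$ to a value $>N/2$. Every edge of $W$ on which this happens is directed outward by both $\omega_k$ and $\omega_{k-1}$. So we may assume that $j\in\{k+1,k+2\}$. Put $\chi=\alpha_k-\alpha_j$. On such an edge $d^*\chi=\omega_k-\omega_j$ is $0$ or $1$, and it is $1$ exactly when $\omega_j$ points inward.

By (W3), $\psi$ and $\chi$ are within $O(1)$ of two linearly independent affine functions. For each height $\theta$, the divergence-free flow $d^*1_{\{\chi>\theta\}}$ is thus confined to a strip of bounded width, along which it carries net flux one. This strip is transversal to the strip containing the boundary of $\{\psi\le N/2\}$. So the net flux across that boundary is one. All the crossings are in the same direction, so there is exactly one. Only $O(N)$ integer steps in height occur along the boundary of $S$, and the claim follows.

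\medskip\noindent{\it Step 3: few arrows cross large level sets.}
Let $\varphi_j=\bar\alpha-\alpha_j$, shifted by a constant so as to be integer-valued. The product $d(\bar\beta-\beta)\cdot d^*\varphi_j$ is nonnegative by (\ref{sign}). By Lemma~\ref{zero} it equals $d(\bar\beta-\beta)\cdot d^*(\alpha-\alpha_j)$, whose sum over all edges is zero because $\alpha-\alpha_j$ has finite support. So the product vanishes on every edge, and (\ref{reversal}) applies. By Proposition~\ref{finite} and (W1), the support of $d^*\varphi_j$ has only finite components.

Let $Y$ be a $*$-connected component of a set $\{\varphi_j>\theta\}$, with $\theta\in\Z$, other than the whole plane. Its boundary edges are directed with $Y$ on the left by $\bar\omega$, and in the opposite way by $\omega_j$. Each connected component of this boundary is finite. The faces touching such a component from outside are not in $Y$, since otherwise $\bar\omega$ would have a clockwise cycle. Hence $Y$ is finite and has a connected boundary, which is a closed directed path for $\omega_j$. For fixed $j$, the boundaries belonging to different $(\theta,Y)$ share no edge, because $|d^*\varphi_j|\le1$.

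Call $Y$ {\it large} if its boundary has a vertex in $S$ and a vertex outside $S$. The boundary of a large component contains an edge directed into $S$ by $\omega_j$. So by Step 2 there are at most $CN$ large components, counting all $j$ and $\theta$. {\it Mark} every arrow that has exactly one of its two faces in some large component. By Lemma~\ref{orient}(ii), applied to $R$ and to $R'$, each component marks at most two arrows. So at most $CN$ arrows are marked.

\medskip\noindent{\it Step 4: unmarked paths are short.}
Let $\gamma$ be a finite path of unmarked arrows whose vertices lie in $S$, and let $\theta_j$ be the minimum of $\varphi_j$ on the faces of $\gamma$. A stretch of $\gamma$ on which $\varphi_j>\theta_j$ lies in a single component $Y$ of $\{\varphi_j>\theta_j\}$. Some arrow of $\gamma$ enters or leaves $Y$, so the boundary of $Y$ has a vertex in $S$. That arrow is unmarked, so $Y$ is not large, and its whole boundary lies in $S$. By Step 2, $Y$ has diameter at most $C$. Thus every face of $\gamma$ is within $O(1)$ of a face of $\gamma$ where $\varphi_j=\theta_j$.

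The difference $\varphi_{j}-\varphi_{j+1}$ is at most $\theta_j-\theta_{j+1}$ where $\varphi_j=\theta_j$, and at least $\theta_j-\theta_{j+1}$ where $\varphi_{j+1}=\theta_{j+1}$. By (W3), this difference is $\Re(i^{j+1}\zeta)+\mathrm{const}+O(1)$. So $\Re(i^{j+1}\zeta)$ varies by only $O(1)$ along $\gamma$. Taking $j=0,1$, we find that the diameter of $\gamma$ is at most an absolute constant $C_1$.

The set $S$ contains a number of order $N^2$ of disjoint squares of side $2C_1+10$. If $N$ is large, one of them contains no marked arrow. An arrow within distance $1$ of the center of this square would begin an unmarked path of diameter greater than $C_1$. So there is no such arrow.
\end{proof}

\section{\large The pattern in the aggregate}

\subsection{\normalsize The limit theorem}

Recall the functions $P_n$ and $M$ of (\ref{PM}).

\begin{theorem}\label{main}
There is a Borel function $\Phi:\C\times(\C/\G)\to\{1,i,-1,-i\}$, satisfying
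\begin{equation}\label{periodic}
\Phi\bigl(M+c,\ p+\tfrac{1+i}2\Re c\bigr)=\Phi(M,p),\qquad c\in\G,
\end{equation}
with the following property. If $z$ is a uniformly random site of $A_n$, then
\[
\Bigl(z/r,\ \ P_n(z)\bmod\G,\ \ \bigl(R_n(z+x)\bigr)_{x\in\G}\Bigr)
\]
converges in distribution as $n\to\infty$, in the product topology, to
\[
\Bigl(w,\ \ p,\ \ \bigl(\Phi(M(w),\,p+M(w)x)\bigr)_{x\in\G}\Bigr),
\]
where $w$ and $p$ are independent and uniform on the unit disc and on $\C/\G$.
\end{theorem}

The proof uses two published estimates. First, Levine and Peres \cite[Theorem 4.1 and section 4.1]{LP17} show that $A_n$ contains the lattice disc of radius $r-C\log r$ and is contained in the disc of radius $r+C\log r$. They also show that if $u(x)>Ck^2$ and $|x|>3k$, then $A_n$ contains the lattice disc of radius $k$ about $x$. It follows that
\begin{equation}\label{rim}
u(x)=O(\log^2r)\quad\text{when}\quad|x|=r+O(\log r).
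\end{equation}
Second, let $\Delta=\dv d$, and let $G$ be the potential kernel, with $\Delta G=4\delta_0$. Then $G(x)=\frac2\pi\log|x|+G_0+O(|x|^{-2})$ for a constant $G_0$, and the increments of the error term are $O(|x|^{-3})$ \cite{FU,KS}.

\begin{proof}[Proof of Theorem~\ref{main}]
{\it Step 1: the flow of particles.}
As in \cite{LP09}, we compare $F$ with the gradient of $u$. Put $s(i^k)=k/4$ for $0\le k\le3$. For an edge $e$ from $x$ to $x'$ with direction $\eta$, let
\[
\sigma(e)=s\bigl(\eta/R_n(x)\bigr)-s\bigl(-\eta/R_n(x')\bigr).
\]
The formula for $N_k$ in Lemma~\ref{curlF} gives
\[
F_1:=F-[\tfrac{1-i}2]=-\tfrac14du+\sigma .
\]
This flow takes its values in $\Z+\frac12$, and $\dv F_1=n\delta_0-1$ on $A_n$. The flow $[\Re z-\frac12]$ is integer-valued and curl-free, with divergence $1$. Hence
\[
j_n=F_1+[\Re z-\tfrac12]
\]
takes its values in $\Z+\frac12$ and is divergence-free on $A_n\setminus\{0\}$. By Lemma~\ref{curlF}, its curl is $t-1$.

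Let
\[
\phi(x)=\tfrac14(|x|^2-r^2)-\tfrac n4\bigl(G(x)-\tfrac2\pi\log r-G_0\bigr),
\]
so that $\Delta\phi=1-n\delta_0$ and $d\phi=[\bar z/2-r^2/(2z)]+O(r^2|e|^{-3})$. Put $v=u/4-\phi$ and $\xi_n=F_1+d\phi=\sigma-dv$. Then
\begin{equation}\label{jn}
j_n=[P_n]+\xi_n+O(r^2|e|^{-3}).
\end{equation}

On the disc $B$ of radius $r-C\log r$ we have $\Delta v=\dv\sigma$. Near the boundary of $B$ we have $v=O(\log^2r)$, by (\ref{rim}). Multiplying the equation by $v1_B$ and summing by parts gives
\begin{equation}\label{energy}
\sum_{e\subset B}\xi_n(e)^2\le C\sum_{e\subset B}\sigma(e)^2+O(r\log^4r).
\end{equation}
In particular the left side is $O(n)$. For fixed $k$, the same argument applies after $v$, $\sigma$ and $\xi_n$ have been averaged over translations by a $k\times k$ box.

At a site $x$ with $u(x)=0$, the flow $F_1$ is bounded on the adjacent edges. If also $\delta r<|x|<(1-\delta)r$ for a fixed $\delta>0$, then $d\phi$ is of order $r$ on one of these edges. By (\ref{energy}), all but $o(n)$ sites of $A_n$ therefore have $u>0$.

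\medskip\noindent{\it Step 2: local limits are stationary rotor states.}
By (\ref{energy}), the laws of
\[
\bigl(z/r,\ P_n(z)\bmod\G,\ \xi_n(z+\cdot),\ R_n(z+\cdot)\bigr)
\]
are tight. Let $(w,p',\xi',R)$ be a subsequential limit. Then $w$ is uniform on the disc, and $\E\,\xi'(e)^2<\infty$. Away from the origin we have $P_n(z+x)=P_n(z)+M(z/r)x+o(1)$ for fixed $x$. So conditionally on $w$, the limit is stationary, with translation by $x$ adding $M(w)x$ to $p'$.

By (\ref{jn}), the flow $[M(w)z+p']+\xi'$ takes its values in $\Z+\frac12$, is divergence-free, and has curl $t-1$. The configuration $R$ is acyclic, by Lemma~\ref{curlF} and the last remark of Step 1. Write the spatial average of $\xi'$ as $[c']$, with $c'\in\C$, and put $p=p'+c'$ and $\xi=\xi'-[c']$. For almost every $w$, the slope $M(w)$ is generic and $(p,\xi,R)$ is a stationary rotor state.

Theorem~\ref{unique} now shows that $R(x)=\Phi(M(w),p+M(w)x)$, for a function $\Phi$ that is the same for all subsequential limits. Taking the conditional expectation of $R(0)$ given $(M(w),p)$, in one such limit, gives a Borel version of $\Phi$ on the region $|M-\frac12|>\frac12$. Adding $[Q_c']$ to the flow of a stationary rotor state changes its slope and intercept as in (\ref{periodic}), and leaves its rotors unchanged. So (\ref{periodic}) holds almost everywhere in this region. We extend $\Phi$ from a unit square in the region so that (\ref{periodic}) holds everywhere.

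Rotating a stationary rotor state by a quarter turn gives another one. Hence, almost everywhere,
\begin{equation}\label{rotate}
\Phi(-M,-ip)=i\,\Phi(M,p),\qquad \Phi(M,-p)=-\Phi(M,p).
\end{equation}

\medskip\noindent{\it Step 3: the intercept.}
It remains to show that $c'=0$. Given $w$, the spatial frequency of each rotor direction in $R$ is the measure of the set of $p$ where $\Phi(M(w),p)$ takes that value, by the ergodic theorem. By (\ref{rotate}), opposite directions have equal frequencies. So the flow $\sigma$ formed from $R$ has spatial average zero.

Write $\sigma^{(k)}$ and $\xi'^{(k)}$ for the averages over a $k\times k$ box, regarded as vectors with a horizontal and a vertical component. Divide the averaged form of (\ref{energy}) by $n$, and pass to the limit along the subsequence. Using Fatou's lemma on the left and bounded convergence on the right, we obtain
\[
\E|\xi'^{(k)}|^2\le C\,\E|\sigma^{(k)}|^2 .
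\]
As $k\to\infty$, the right side tends to zero and the left side tends to $\E|c'|^2$. So $p'=p$, and every subsequential limit has the stated law.
\end{proof}

\subsection{\normalsize Consequences}

\begin{cor}\label{consequences}
(i) For every $\epsilon>0$ there is a function $\Phi_\epsilon$ on $(\C/2\G)\times(\C/\G)$, constant on the cells of a finite grid, such that for all large $n$,
\[
R_n(z)=\Phi_\epsilon\Bigl(\frac12-\frac{n}{2\pi z^2},\ \frac{n}{2\pi z}+\frac{z-1}2\Bigr)
\]
at all but $\epsilon n$ sites $z\in A_n$.

(ii) For every finite pattern $\Pi$ of rotors there is a Borel function $f_\Pi:\C\to[0,1]$, with periods $2$ and $2i$, such that for every continuous $g$ on $\C$,
\[
\frac1{r^2}\sum_{\substack{z\in A_n\\ \Pi\text{ occurs at }z}}g(z/r)\longrightarrow\int_{|w|<1}g(w)\,f_\Pi(1/w^2)\,dw,
\]
where $dw$ is area measure.

(iii) Each of the four directions is taken by $n/4+o(n)$ of the rotors in $A_n$.

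(iv) For almost every $w$, the limiting pattern at $w$ is isomorphic, as a measure-preserving action of $\Z^2$, to the rotation $p\mapsto p+M(w)x$ of $\C/\G$. In particular it has zero entropy and no nonzero period.
\end{cor}

\begin{proof}
By (\ref{periodic}), $\Phi$ is periodic under $2\G$ in its first variable. The law of $(M(w),p)$ is absolutely continuous. So there is a step function $\Phi_\epsilon$ that differs from $\Phi$ with probability less than $\epsilon/2$, and its discontinuities have probability zero. This gives (i).

The measure of the set of $p$ for which $x\mapsto\Phi(M,p+Mx)$ shows the pattern $\Pi$ is periodic in $M$ under $\G$, by (\ref{periodic}). Since $M(w)=\frac12(1-1/w^2)$, this gives (ii). Part (iii) follows from (\ref{rotate}) and the identity $M(iw)=1-M(w)$.

For (iv) we must show that $R$ determines $p$. Take two copies of the stationary state that are conditionally independent given $R$. The difference of their flows $\xi$ is stationary, divergence-free and curl-free, with zero averages. It is therefore orthogonal to itself, as in Lemma~\ref{zero}, and so vanishes. Both flows $j$ take their values in $\Z+\frac12$, so the two intercepts agree.
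\end{proof}

\section{\large Conjectures}

We have characterized $\Phi$ by a uniqueness theorem, and have proved only that it is measurable. This is why Corollary~\ref{consequences}(i) involves an approximating step function. The following would allow $\Phi$ itself to be used, with only $o(n)$ exceptional sites.

\begin{conjecture}
The function $\Phi$ has a version that is continuous at almost every point.
\end{conjecture}

Our proof gives no rate of convergence. It also says nothing about the null set of points $w$ at which $M(w)$ is not generic. This set includes the points with $M(w)\in\G$, which form a square lattice in the coordinate $1/w^2$.

Theorem~\ref{main} covers clockwise rotors by reflection. It does not cover the cyclic order east, west, north, south, for which the formula for $\curl F$ in Lemma~\ref{curlF} fails. Nor does it cover higher dimensions, where there are no conjugate functions. We expect the conclusion to survive in both cases.

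\begin{conjecture}
For every $d\ge2$ and every cyclic ordering of the cardinal directions, the final rotor configuration in $\Z^d$ has a local limit at almost every point of the limiting ball. This limit depends only on the Hessian of the limiting odometer at that point.
\end{conjecture}

\end{document}
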